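# The sharp dissipation threshold for Kirchhoff equations: global existence and small-data blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ghisi and Gobbino proved that the nondegenerate Kirchhoff equation $\varepsilon u''+b(t)u'+m(|A^{1/2}u|^2)Au=0$ is globally solvable for small $\varepsilon$ when $b(t)=(1+t)^{-1}$. They left weaker dissipation open. We show that the relevant condition is $\liminf_{t\to\infty}(\log t)^{-1}\int_0^t b>0$. If it fails, there is a smooth $m$, close to 1, such that for every $\varepsilon>0$ some arbitrarily small Sobolev data on $\mathbb R^d$ blow up in finite time. No external force is used, and $b=0$ is included. If the condition holds, $b$ is nonincreasing and $A$ is coercive, we prove global existence for small $\varepsilon$.

## 1. Introduction

Let $A$ be a nonnegative self-adjoint operator on a real Hilbert space. Let $m\in C^1([0,\infty))$ satisfy $\inf m>0$, and let $b\ge0$ be continuous. We consider
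$$\varepsilon u''+b(t)u'+m(|A^{1/2}u|^2)Au=0,\qquad (u,u')(0)=(u_0,u_1).\tag{1}$$
Put
$$\|(u_0,u_1)\|_r^2=|(1+A)^{(r+1)/2}u_0|^2+|(1+A)^{r/2}u_1|^2,\qquad B(t)=\int_0^t b.$$
We use the standard local theory (see [1, §3.3] and [13]). Data with finite norm $\|\cdot\|_1$ give a unique local solution in $C^0(D(A))\cap C^1(D(A^{1/2}))$. It continues, forward or backward, as long as $\|(u,u')\|_1$ stays bounded.

We study the following property of the pair $(A,b)$.

**(G)** For every such $m$ and every $R>0$ there is $\varepsilon_0>0$ such that the solution of (1) is global whenever $\varepsilon<\varepsilon_0$ and $\|(u_0,u_1)\|_1\le R$.

### Previous results

For $b=(1+t)^{-p}$, global existence for small $\varepsilon$ is due to de Brito and to Yamada when $p=0$ (see the survey [2]), and to Yamazaki [6] when $p<1$. Ghisi and Gobbino [1] treated $p=1$, and their proof gives (G) for every $A$. Yamazaki independently obtained results for $p=1$. The coercive case was refined in [3]. For $p>1$, nonconstant solutions cannot decay, and global existence is stated as an open problem in [1, 2].

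Without dissipation, small data on $\mathbb R^d$ give global solutions under additional spatial decay assumptions [9]. On tori, long lifespans and chaotic energy exchanges are known [7, 8].

The strongest blow-up result I know of is the recent preprint [5], which completes the programme of [4]. It gives finite-time blow-up for a *forced* abstract equation, with a nonlinearity far from constant. I know of no earlier blow-up example for (1).

### New results

The threshold is the condition
$$\liminf_{t\to\infty}\frac{B(t)}{\log t}>0.\tag{L}$$

**Theorem 1 (blow-up).** *Let $b_0\ge0$ be bounded and continuous, and suppose that it does not satisfy* (L). *There is $m\in C^\infty([0,\infty))$, with $m-1$ compactly supported and as small as we wish in any prescribed $C^k$ norm, that has the following property.*

*Let the spectrum of $A$ contain a half-line, and let $b$ be continuous with $0\le b\le Cb_0$ for some $C$. Then for all $\varepsilon>0$, $r\ge1$ and $R>0$ there are data with $\|(u_0,u_1)\|_r<R$ for which the solution of* (1) *has finite lifespan.*

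**Theorem 2 (global existence).** *Let $A$ be coercive, and let $b\in C^1$ be positive and nonincreasing. If* (L) *holds, then* (G) *holds.*

**Corollary 3.**

1. *For $A=-\Delta$ on $\mathbb R^d$, property* (G) *fails whenever $b(t)=o(1/t)$. Thus the rate $1/t$ in [1] is optimal. A single $m$ gives small-data blow-up for all $p>1$ and for $b=0$.*
2. *Let $A$ be coercive with a half-line in its spectrum, for instance $A=1-\Delta$. For positive nonincreasing $b\in C^1$, property* (G) *holds if and only if* (L) *holds.*

For the single $m$ in part 1, take $b_0(t)=((e+t)\log(e+t))^{-1}$.

Theorem 1 has some limitations. The data depend on $\varepsilon$ and $r$, so it does not give one datum that blows up along a sequence $\varepsilon\to0$. The function $m$ is not monotone. Neither $m(\sigma)=1+\sigma$ nor bounded domains are covered.

### Method

We use frequencies $\lambda_k$ with $\lambda_{k+2}\approx\lambda_{k+1}+\lambda_k$. At stage $k$ the energy passes from the modes $(k,k+1)$ to the modes $(k+1,k+2)$, and the durations of the stages are summable. Between two transfers there is a long wait, during which KAM tori prevent the two dominant energies from drifting. A fixed point argument selects the frequencies and the data.

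The idea of chaining rescaled transfers in finite total time comes from [4]; compare also the cascade in [12]. Resonant triplets for Kirchhoff equations were identified in [7], and Fibonacci triplets were used in [8]. Apart from the local theory and textbook results, the only external input is Moser's twist theorem.

## 2. Proof of Theorem 2

Constants in this section do not depend on $\varepsilon\le1$ or on the data in the ball of radius $R$.

By (L), there is $K$ with $\log(1+t)\le KB(t)+C$. Monotonicity gives $B(t+1/b(t))\le B(t)+1$. Hence
$$e^{-KB(t)}\le Cb(t).\tag{2}$$

Put $\sigma=|A^{1/2}u|^2$ and $c=m(\sigma)$. The Hamiltonian $\varepsilon|u'|^2+\int_0^\sigma m$ is nonincreasing, so $0<\mu_1\le c\le\mu_2$ and $|m'(\sigma)|\le C$. Let $z=|A^{1/2}u'|$ and $F=\varepsilon z^2/c+|Au|^2$. The equation and coercivity give
$$F'=-\Big(2b+\varepsilon\frac{c'}c\Big)\frac{z^2}{c},\qquad \varepsilon\frac{|c'|}{c}\le C_0\sqrt\varepsilon\,F.$$
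On the maximal initial interval where $C_0\sqrt\varepsilon F<b$, we have $F'\le-bz^2/\mu_2$. It suffices to prove $F\le C_1b$ there. For $C_0C_1\sqrt\varepsilon<1$, this interval is then the whole lifespan, and the bound on $F$ makes the solution global.

Since $F$ is nonincreasing, the bound is clear if $\inf b>0$, and also on any fixed interval $[0,t_1]$. So assume $b\to0$. Put
$$Q=\langle A^{1/2}u',A^{1/2}u\rangle,\qquad k=4K/\mu_1,\qquad V=F+k\varepsilon bQ.$$
Then $|Q|\le Cz|Au|$ and $\varepsilon Q'=\varepsilon z^2-bQ-c|Au|^2$. For small $\varepsilon$ we get $F/2\le V\le2F$ and
$$V'\le-\frac{bz^2}{\mu_2}+kb\big(\varepsilon z^2+Cbz|Au|-\mu_1|Au|^2\big)+Ck\sqrt\varepsilon\,|b'|F.$$
Choose $t_1$, independent of $\varepsilon$, with $b(t_1)$ small. For $t\ge t_1$ and small $\varepsilon$,
$$V'\le-2KbF+\tfrac12|b'|F\le(-Kb+|b'|)V.$$
Since $\int_0^\infty|b'|\le b(0)$, this gives $F\le Ce^{-KB}$. Now (2) completes the proof. ∎

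## 3. Reduction of Theorem 1 to a cascade

Sections 4 and 5 prove the following statement about the equation
$$v''+\beta(t)v'+\big(1+\eta\,h(|A^{1/2}v|^2)\big)Av=0.\tag{3}$$
Let $\Pi$ be the spectral projection of $A^{1/2}$ on $(2,\infty)$.

**Proposition 4.** *There are $f\in C_c^\infty((0,2))$ and an integer $l_0\ge2$ such that, for every $r\ge1$, there are $K,n_0,\gamma_0>0$ with the following property. Let $n\ge n_0$ be real, $\eta=e^{-n}$ and $T=4Kn/\eta$. Assume that the spectrum of $A$ contains $[1/4,\infty)$, that $h$ is smooth, that $\beta$ is continuous, and that*
$$\|h-f\|_{C^{l_0}([0,3])}\le\eta,\qquad 0\le\beta\le1/\eta,\qquad\int_0^T\beta\le\gamma_0.$$
*Then* (3) *has a solution on some interval $[0,t_*)$, with $t_*<T$, for which $\|(v,v')\|_1$ is unbounded. Its data have spectral support in $\{A^{1/2}\ge1/2\}$ and satisfy*
$$|v'(0)|^2+|A^{1/2}v(0)|^2\le2,\qquad\|(\Pi v(0),\Pi v'(0))\|_r\le\eta.$$

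To apply it, we need long time intervals with little dissipation. Write $B_0(t)=\int_0^tb_0$.

**Lemma 5.** *If $b_0$ does not satisfy* (L), *then for every $N\ge1$ there are $T\ge0$ and $P\ge N$ with*
$$B_0(T+NP)-B_0(T)\le\frac1N,\qquad e^{NB_0(T)}\le P,\qquad\int_0^Te^{N(B_0(T)-B_0(t))}dt\le\frac PN.$$

*Proof.* Let $I(T)=1+\int_0^Te^{-NB_0}$ and $P=Ne^{NB_0(T)}I(T)$. The last two inequalities hold for every $T$.

Suppose the first fails for every $T$. Then $B_0$ is unbounded. Let $T_j$ be the first time at which $NB_0=j$. We have $T_{j+1}-T_j\le N^2e^jI(T_j)$, and hence $I(T_{j+1})\le(1+N^2)I(T_j)$. So $T_j$ grows at most exponentially in $j$. This implies (L), a contradiction. ∎

### Proof of Theorem 1

*The nonlinearity.* Apply Lemma 5 with a rapidly increasing sequence $N_i\ge i^2$, obtaining $T_i$ and $P_i$. Define $n_i$ by $n_ie^{n_i}=P_i$, and set
$$\eta_i=e^{-n_i},\qquad\delta_i=\eta_i^{1/i},\qquad m(\sigma)=1+\sum_{i\ge i_0}\eta_if(\sigma/\delta_i).$$
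For $i\ge2k$, the $C^k$ norm of the $i$-th term is at most $C_k\sqrt{\eta_i}$. Take $i_0\ge2l_0$, and let $N_i$ grow so fast that
$$\delta_i\le\delta_{i-1}^4,\qquad C_{l_0}\sqrt{\eta_i}\le2^{-i}\eta_{i-1}^2.$$
Then $m$ is smooth. Increasing $i_0$ makes $m-1$ as small as required; in particular we may assume $1/2\le m\le2$.

Put $h_i(\sigma)=(m(\delta_i\sigma)-1)/\eta_i$. For large $i$, the terms of $m$ with index less than $i$ vanish on $[0,\delta_i^{1/2}]$. Therefore
$$\|h_i-f\|_{C^{l_0}([0,\delta_i^{-1/2}])}\le\eta_i.\tag{4}$$

*Rescaling.* Fix $A,b,\varepsilon,r$. Constants may now depend on these, but not on $i$. Choose $\Lambda>0$ such that the spectrum of $\tilde A=A/\Lambda^2$ contains $[1/4,\infty)$. The substitution
$$v(t)=\Lambda\delta_i^{-1/2}u(T_i+\sqrt\varepsilon\,t/\Lambda)$$
turns (1) into (3), with $\tilde A$, $\eta_i$, $h_i$ and
$$\beta(t)=\frac{b(T_i+\sqrt\varepsilon\,t/\Lambda)}{\Lambda\sqrt\varepsilon}.$$
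By (4) and the first inequality of Lemma 5, Proposition 4 applies for large $i$. It gives a solution that blows up after the original time $T_i$.

*Continuation to the original time zero.* For $-\Lambda T_i/\sqrt\varepsilon\le t\le0$, put $\Gamma(t)=2\int_t^0\beta$. The other two inequalities of Lemma 5 give, for large $i$,
$$e^{\Gamma}\le e^{Cn_i/i^2}\le\delta_i^{-1/4},\qquad\eta_i\int_{-\Lambda T_i/\sqrt\varepsilon}^0e^\Gamma dt\le Cn_i/i^2.\tag{5}$$
Write $\sigma=|\tilde A^{1/2}v|^2$ and $c=1+\eta_ih_i(\sigma)$. The Hamiltonian identity gives $|v'|^2+\sigma\le Ce^\Gamma$ backward in time. So $\sigma$ stays in the range of (4), and $|h_i'(\sigma)|\le C$.

The quantity $F=|\tilde A^{r/2}\Pi v'|^2+c|\tilde A^{(r+1)/2}\Pi v|^2$ obeys the linear energy estimate
$$F(t)\le2\eta_i^2\exp\Big(\Gamma(t)+\int_t^0|c'|/c\Big).$$
As long as $F\le e^\Gamma$, we have $|c'|\le C\eta_i(|v'|^2+\sigma+F)\le C\eta_ie^\Gamma$. By (5), $\int_t^0|c'|/c\le n_i$ for large $i$, which improves the bound to $F\le2\eta_ie^\Gamma$.

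The solution therefore continues to the original time zero. Its spectral support does not change, so
$$\|(u_0,u_1)\|_r^2\le C\delta_i\cdot\delta_i^{-1/4}\longrightarrow0.\qquad∎$$

## 4. Constants and the two-mode system

Put
$$g=\frac{1+\sqrt5}2,\qquad q=\frac1{1+g^2}=0.276\ldots,\qquad\mu=\frac1{60},\qquad\Omega=[\tfrac15,\tfrac25]\times[\tfrac35,\tfrac45].$$
The remaining constants are chosen in the following order.

1. A small absolute constant $a>0$, and $\ell=(5/a)\log(2/a)$.
2. A number $\gamma>0$, small in terms of $a$.
3. A large $d$ and a small $\rho>0$, in terms of $\gamma$, and $M=\lceil\log_g\rho^{-3/2}\rceil$.
4. $K=(2r+4)/\mu$.
5. A large $n_0$ and a small $\gamma_0$.

From now on, $C$ and $O(\cdot)$ denote absolute constants, and $C_\ell$ depends only on $\ell$. The symbols $C_*$ and $O_*(\cdot)$ may depend on the constants in 1–4. A quantity is $o(1)$ if it tends to zero as $n\to\infty$ and $\gamma_0\to0$, uniformly in all indices and in the truncation parameter $N$ introduced below.

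Define $f=\chi f_0$, where
$$f_0(\sigma)=2(2\sigma-1)^2-2-\gamma\sigma/4.$$
Here $\chi\in C_c^\infty((0,2))$ takes values in $[0,1]$ and equals 1 on $[\rho,3/2]$. For $i=1,2$, we require $|\chi^{(i)}|\le C\rho^{-i}$ on $[0,\rho]$ and $|\chi^{(i)}|\le C$ elsewhere. Note that $f$ does not depend on $r$. Since $f_0(0)=0$,
$$|f|+|f'|\le C,\qquad|f''|\le C/\rho.$$
On $[0,3/2]$, the difference $f_1=f-f_0$ is supported in $[0,\rho]$, with $|f_1|\le C\rho$ and $|f_1'|\le C$.

For $E\in\Omega$ and $\varphi\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, let
$$S(E,\varphi)=E_1\cos^2(\varphi_1/2)+E_2\cos^2(\varphi_2/2).$$
Write $\langle\cdot\rangle$ for the mean over $\mathbb T^2$. The set $\{S\le\rho\}$ has measure $O(\rho)$, so
$$\langle|f_1(S)|\rangle\le C\rho^2,\qquad\langle|f_1'(S)|\rangle\le C\rho.\tag{6}$$

**Moser's small twist theorem** ([10]; see also [11]). *There is an integer $l$ such that, for each $\alpha>0$, there is $\epsilon_*>0$ with the following property. Let $0<\delta\le1$, let $\omega\in\mathbb R$, and let $I$ be an interval of length $\alpha$. Consider an embedding*
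$$(\theta,y)\mapsto\big(\theta+\omega+\delta y+\delta F_1(\theta,y),\ y+\delta F_2(\theta,y)\big)$$
*of $\mathbb T\times I$ into $\mathbb T\times\mathbb R$ with $\|F_1\|_{C^l}+\|F_2\|_{C^l}\le\epsilon_*$. If every noncontractible Jordan curve meets its image, then $\mathbb T\times I$ contains an invariant curve that is a graph over $\mathbb T$.*

We take $l_0=l+2$. A dot denotes $d/d\tau$.

**Lemma 6.** *Let $\Lambda_1=1$, $|\Lambda_2-g|\le\eta$ and $0\le s\le\eta$. Suppose that on an interval $J$, for $i=1,2$,*
$$\dot E_i=\Lambda_ih(S+s)E_i\sin\varphi_i+R_i,\qquad\dot\varphi_i=\Lambda_i\Big(\frac2\eta+h(S+s)(1+\cos\varphi_i)\Big)+\tilde R_i,$$
*where $|R_i|,|\tilde R_i|\le R(\tau)$. Suppose also that $|E_1-q|\le1/50$ and $49/50\le E_1+E_2\le1+\gamma/100$ on $J$. Then, for $\hat\tau,\tau\in J$,*
$$|E_1(\tau)-E_1(\hat\tau)|\le o(1)+C\Big|\int_{\hat\tau}^\tau e^{C_*\sqrt\eta\,|\tau-\tau'|}R(\tau')\,d\tau'\Big|,$$
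*uniformly in the length of $J$.*

*Proof. Normal form.* First let $R=0$. Apart from the constant terms $2\Lambda_i/\eta$, the vector field is $V+O_*(\eta)$. Here $V$ is obtained by replacing $(h,s,\Lambda_2)$ with $(f,0,g)$. All remainders in this proof are estimated in $C^{l+1}$.

The vector $(\omega_1,\omega_2)=(2,2g)$ is Diophantine, so $\sum_i\omega_i\partial_{\varphi_i}U=\langle V\rangle-V$ has a smooth solution $U$. Put
$$G(E)=\Big\langle\int_0^Sf\Big\rangle,\qquad(I,\theta)=(E,\varphi)+\eta U(E,\varphi).$$
The $E$-components of $V$ are $\varphi$-derivatives, so they have mean zero. In the new variables,
$$\dot I=O_*(\eta),\qquad\dot\theta_i=2\Lambda_i/\eta+\omega_i\partial_iG(I)+O_*(\eta).\tag{7}$$

*Confinement.* The system is Hamiltonian with respect to $\sum_i dE_i\wedge d\varphi_i/(2\Lambda_i)$. Its Hamiltonian is
$$E_1+E_2+\eta\int_0^{S+s}h=I_1+I_2+O_*(\eta).$$
Fix its value $H_0\le1+\gamma/100+O(\eta)$, and use $\theta_1$ as the independent variable in (7). The return map to $\{\theta_1=0\}$ is
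$$(\theta_2,I_2)\mapsto\big(\theta_2+2\pi\Lambda_2+\eta\,y(I_2),\ I_2\big)+O_*(\eta^2),$$
where $y(I_2)=2\pi g\,(\partial_2G-\partial_1G)(H_0-I_2,I_2)$. By (6),
$$4(\partial_2-\partial_1)^2G=\big\langle f'(S)(\cos\varphi_2-\cos\varphi_1)^2\big\rangle=8(H_0-1)-\frac\gamma4+O(\rho)\le-\frac\gamma8.$$
So $y$ is a coordinate, with bounds uniform in $\eta$ and $H_0$.

By the Poincaré–Cartan invariant, the return map preserves the integral of $\sum_iE_i\,d\varphi_i/(2\Lambda_i)$ over closed curves. The differential of this form is an area form on the section. Hence every noncontractible Jordan curve meets its image.

Apply Moser's theorem with $\delta=\eta$. Given any fixed distance, for small $\eta$ there are invariant graphs within that distance on both sides of the initial point. The annulus between them is invariant. Thus $E$ changes by $o(1)$ over all positive and negative times.

*Perturbation.* For general $R$, compare with the unperturbed solution $(\bar I,\bar\theta)$ that has the same value at $\hat\tau$. The change of variables has derivative $\mathrm{Id}+O_*(\eta)$. By (7), the quantity $D=|I-\bar I|+\sqrt\eta\,|\theta-\bar\theta|$ satisfies
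$$|\dot D|\le C_*\sqrt\eta\,D+CR.$$
Gronwall's inequality completes the proof. ∎

## 5. Proof of Proposition 4

Fix $N\ge1$. We construct a solution that performs $N$ transfers, with estimates independent of $N$, and then let $N\to\infty$.

### 5.1 Frequencies, stages and modes

Given parameters $\kappa_k\in[-1,1]$ for $0\le k<N$, set
$$\lambda_0=1,\qquad\lambda_1=g,\qquad\lambda_{k+2}=\lambda_{k+1}+(1+\eta\kappa_k/2)\lambda_k.$$
By induction, $|\lambda_{k+1}/\lambda_k-g|\le\eta$. In particular, $(3/2)^k\le\lambda_k\le2^k$. Put
$$L_k=K(n+k),\qquad\vartheta_k=e^{-\mu L_k}=(\eta e^{-k})^{2r+4}.$$

We use a slow time $\tau$. Let $\tau_0=0$, $\bar\tau_k=\tau_k+L_k$ and $\tau_{k+1}=\bar\tau_k+\ell$. *Stage $k$* consists of the wait $W_k=[\tau_k,\bar\tau_k]$ and the transfer $X_k=[\bar\tau_k,\tau_{k+1}]$. On stage $k$, real time is defined by $dt/d\tau=1/(\eta\lambda_k)$. The total real time is at most $(3Kn+C_*)/\eta<T$.

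For a coefficient $c=1+\eta w$ with $|w|\le17$, and for $0\le j\le N+1$, *mode $j$* is a nonzero solution of
$$x_j'=\lambda_jy_j,\qquad y_j'=-\lambda_jcx_j-\beta y_j.$$
Write $x_j=\sqrt{E_j}\cos(\varphi_j/2)$ and $y_j=-\sqrt{E_j}\sin(\varphi_j/2)$, with $\varphi_j$ real and continuous. For all other indices put $E_j=0$. On stage $k$, with $\tilde\beta=\beta/(\eta\lambda_k)$,
$$\begin{aligned}(\log E_j)^{\boldsymbol\cdot}&=\frac{\lambda_j}{\lambda_k}\,w\sin\varphi_j-\tilde\beta(1-\cos\varphi_j),\\ \dot\varphi_j&=\frac{\lambda_j}{\lambda_k}\Big(\frac2\eta+w(1+\cos\varphi_j)\Big)-\tilde\beta\sin\varphi_j.\end{aligned}\tag{8}$$
Note that $\int\tilde\beta\,d\tau\le\gamma_0$. Define the resonant phases
$$p_k=\varphi_{k+2}-\varphi_{k+1}-\varphi_k-\pi/2.$$

Since $A$ need not have eigenvalues, we realize the modes by narrow spectral bands. The spectral projections of $A^{1/2}$ on rational open subintervals of $[1/2,\infty)$ are nonzero. By Baire's theorem, some vector $z$ lies in none of their kernels. For $0<\alpha_j\le1/10$, let $z_j$ be the normalization of
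$$(\alpha_j-|A^{1/2}-\lambda_j|)_+\,z.$$
These unit vectors have disjoint spectral supports and depend continuously on the $\lambda_j$.

Let $v_j$ solve $v_j''+\beta v_j'+cAv_j=0$ with $A^{1/2}v_j(0)=x_j(0)z_j$ and $v_j'(0)=y_j(0)z_j$. On its band, $A^{1/2}$ differs from $\lambda_j$ by at most $\alpha_j$. By Gronwall's inequality, we can fix $\alpha_j$, depending only on $j,n,K$, so that for all admissible $c$ and $\beta$,
$$|A^{1/2}v_j-x_jz_j|+|v_j'-y_jz_j|\le\vartheta_j\sqrt{E_j}\qquad(0\le t\le T).\tag{9}$$
Put $v=\sum_jv_j$, $\sigma_j=|A^{1/2}v_j|^2$ and $\sigma=\sum_j\sigma_j=|A^{1/2}v|^2$. Then $v$ solves (3) wherever $w=h(\sigma)$.

### 5.2 A system with cut-offs

Define truncated energies $\hat E_j$ as follows.

- On $X_k$: $\hat E_j=\min(E_j,1)$ for $j=k,k+1,k+2$.
- On $W_k$: $(\hat E_k,\hat E_{k+1})$ is the point of $\Omega$ nearest to $(E_k,E_{k+1})$.
- On the first $d$ units of $W_k$: $\hat E_{k-1}=\min(E_{k-1},1/100)$.
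- On the last $d$ units of $W_k$: $\hat E_{k+2}=\min(E_{k+2},1/100)$.
- In all other cases: $\hat E_j=0$.

Write $[x]_\gamma$ for the point of $[-\gamma,\gamma]$ nearest to $x$. We close the system by setting
$$\xi=\sum_j\hat E_j\cos\varphi_j,\qquad w=2\xi^2-2+\big[h(\sigma)-2\xi^2+2\big]_\gamma.\tag{10}$$
Then $|w|\le17$. Only a bounded part of the spectrum is involved, so this is an ordinary differential equation in a Hilbert space. It is locally Lipschitz, has linear growth, and switches at finitely many fixed values of $\tau$. Its solution exists on $[0,\bar\tau_N]$ and depends continuously on the initial values and on the $\kappa_k$.

**Averaging.** Let $\Psi$ be a fixed continuous function of the variables $\hat E_j\in[0,1]$ and $\varphi_j\in\mathbb T$ with $|j-k|\le M$. Let $\bar\Psi$ be its time average along the linear flow $\varphi_j\mapsto\varphi_j+g^{j-k}t$. On any interval of length at most 1 in stage $k$,
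$$\int\Psi\,d\tau=\int\bar\Psi\,d\tau+o(1).\tag{11}$$
To see this, split the interval at the switching times, and then into pieces of length $\sqrt\eta$. On each piece, (8) shows that $\hat E_j$ and $\varphi_j-2g^{j-k}\tau/\eta$ vary by $o(1)$, while the linear flow runs for time $2/\sqrt\eta$. Time averages along a linear flow converge uniformly: this is clear for trigonometric polynomials and follows in general by approximation. This proves (11).

Consider the window
$$J_k=[\tau_k+d,\ \bar\tau_{k+1}-d],\qquad0\le k<N.$$
On $J_k$, only $(e_0,e_1,e_2):=(\hat E_k,\hat E_{k+1},\hat E_{k+2})$ can be nonzero. The only three-wave resonance among $1,g,g^2$ is $1+g=g^2$. For $j=k,k+1,k+2$, the time averages of $(2\xi^2-2)e^{\mathrm i\varphi_j}$ are therefore, respectively,
$$-\mathrm i\,e_1e_2e^{-\mathrm ip_k},\qquad-\mathrm i\,e_0e_2e^{-\mathrm ip_k},\qquad\mathrm i\,e_0e_1e^{\mathrm ip_k}.$$
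Let $\nu=1$ on stage $k$ and $\nu=1/g$ on stage $k+1$. From (8), (10) and (11) we obtain, on $J_k$,
$$\begin{aligned}(\log E_k)^{\boldsymbol\cdot}&\approx-\nu\,e_1e_2\cos p_k,&(\log E_{k+1})^{\boldsymbol\cdot}&\approx-\nu g\,e_0e_2\cos p_k,\\(\log E_{k+2})^{\boldsymbol\cdot}&\approx\nu g^2e_0e_1\cos p_k,&\dot p_k&\approx\nu(\kappa_k-\Delta\sin p_k),\end{aligned}\tag{12}$$
where $\Delta=g^2e_0e_1-ge_0e_2-e_1e_2$. The sign $\approx$ means that the integrals of the two sides differ by at most $C\gamma$ on every subinterval of length at most 1.

The cut-offs ensure that $|\Delta|\le C$ and
$$\Delta\ge\tfrac14\ \text{ on }J_k\cap W_k,\qquad\Delta\le-\tfrac1{10}\ \text{ on }J_k\cap W_{k+1}.\tag{13}$$

### 5.3 Choice of the parameters

Take $\varphi_0(0)=\varphi_1(0)=0$ and
$$E_0(0)=q+Y,\qquad E_1(0)=1-q-Y,\qquad\log E_{k+2}(0)=\zeta_k,\qquad p_k(0)=p_k^0.$$
The parameters range over the closed convex set
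$$|Y|\le\tfrac1{100},\qquad|\kappa_k|\le1,\qquad p_k^0\in\mathbb R,\qquad\zeta_k\le-3\mu L_{k+2}\qquad(0\le k<N).$$
Put $Y_k=(-1)^k(E_k(\tau_k)-q)$, so that $Y_0=Y$. Let $\chi_0(y)$ equal 1 for $|y|\le1/200$, equal 0 for $|y|\ge1/100$, and be linear in between. Define
$$Z=\sum_{k=0}^NY_k\big(1-\chi_0(Y_k)\big)\prod_{i<k}\chi_0(Y_i).$$
Consider the following self-map of the parameter set:
$$Y\mapsto[Y-Z]_{1/100},\qquad\kappa_k\mapsto[\kappa_k-p_k(\max J_k)]_1,\qquad p_k^0\mapsto p_k^0-p_k(\min J_k),$$
$$\zeta_k\mapsto\min\big\{-3\mu L_{k+2},\ \zeta_k+\log a-\log E_{k+2}(\bar\tau_k)\big\}.$$
It is continuous, and its image is bounded by (8). Brouwer's theorem gives a fixed point, which we use from now on.

If $|Y|=1/100$, then $Z=Y$ and $Y$ is not fixed. So $|Y|<1/100$, and the fixed point satisfies
$$Z=0,\qquad p_k(\min J_k)=0,\qquad E_{k+2}(\bar\tau_k)\le a.\tag{14}$$
The last inequality is an equality unless $\zeta_k=-3\mu L_{k+2}$.

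**Lemma 7.** *We have $|p_k|\le C_\ell\gamma$ on $J_k$.*

*Proof.* Partition $J_k$ into intervals with lengths in $[1/2,1]$. Let $\tilde p$ agree with $p_k$ at the nodes, with $\dot{\tilde p}-\nu(\kappa_k-\Delta\sin p_k)$ constant between consecutive nodes. By (12), $|\tilde p-p_k|\le C\gamma$, and almost everywhere
$$\dot{\tilde p}=\nu(\kappa_k-\Delta\sin\tilde p)+O(\gamma).$$

Suppose $\kappa_k>C_1\gamma$, where $C_1$ is a large absolute constant. Then $\tilde p$ is strictly increasing whenever it is near zero. It starts at zero, so $p_k(\max J_k)>0$. The fixed point equation then forces $\kappa_k=-1$, a contradiction. The case $\kappa_k<-C_1\gamma$ is symmetric.

Hence $|\kappa_k|\le C_1\gamma<1$, and the fixed point equation gives $p_k(\max J_k)=0$. By (13), an interval $|\tilde p|\le C\gamma$ is forward invariant on $J_k\cap W_k$ and backward invariant on $J_k\cap W_{k+1}$. Since $\tilde p$ vanishes at both ends of $J_k$, this proves the bound on these two sets. Gronwall's inequality gives it on $X_k$. ∎

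The product of the coordinates is at least $3/25$ on $\Omega$. Also $3g^2/25>0.3$ and $3/(25g)>4\mu$. Thus (12) and Lemma 7 give, for $\tau<\tau'$,
$$\begin{aligned}\log E_{k+2}(\tau')-\log E_{k+2}(\tau)&\ge0.3(\tau'-\tau)-1&&\text{on }J_k\cap W_k,\\ \log E_k(\tau')-\log E_k(\tau)&\le-4\mu(\tau'-\tau)+1&&\text{on }J_k\cap W_{k+1}.\end{aligned}\tag{15}$$
On the remaining $d$ units of each wait, these logarithms change by at most $C_*$. Consequently, for large $n$ and $k<N$, if $E_{k-1}(\tau_k)\le a$ then
$$E_{k-1}(\tau)\le3a\,e^{-3\mu(\tau-\tau_k)},\qquad E_{k+2}(\tau)\le3a\,e^{-3\mu(\bar\tau_k-\tau)}\qquad\text{on }W_k.\tag{16}$$

### 5.4 The cut-offs are inactive

Call mode $j$ *dormant* on $[0,\tau_{j-2}]$ (when $j\ge2$) and for $\tau\ge\bar\tau_{j+1}$. On $W_i$, all modes except $i-1,\dots,i+2$ are dormant. On $X_i$, all except $i,i+1,i+2$ are dormant.

**Lemma 8.** *Let $k<N$, and suppose that $|Y_i|\le1/100$ for all $i\le k$. Then on $[0,\tau_{k+1})$:*

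- (a) *$w=h(\sigma)$;*
- (b) *every dormant mode satisfies $E_j\le\vartheta_j$;*
- (c) *$|E_i-q|\le1/50$ on $W_i$, for $i\le k$.*

*Moreover,*
$$E_k(\tau_{k+1})\le a,\qquad|Y_{k+1}-g^2Y_k|\le1/1000.\tag{17}$$

*Proof.* We use induction on $k$. We may assume (a)–(c) on $[0,\tau_k)$ and (16) on $W_0,\dots,W_k$. Let $\tau^*\in[\tau_k,\tau_{k+1}]$ be maximal such that (a)–(c) hold on $[0,\tau^*)$. We derive strictly better estimates on $[0,\tau^*]$.

**Step 1: total energy.** By (a), the quantity $|v'|^2+\sigma+\eta\int_0^\sigma h$ has $t$-derivative $-2\beta|v'|^2$. Initially it equals $1+o(1)$. Using (9) and $\int\beta\le\gamma_0$, we get
$$\sum_jE_j=1+o(1),\qquad2\sigma-1=\sum_jE_j\cos\varphi_j+o(1).\tag{18}$$
In particular $\sigma<3/2$. By (b), the dormant modes have total energy $O(\eta^6)$. By (c) and (16), $(E_i,E_{i+1})\in\Omega$ on $W_i$.

**Step 2: dormant modes.** We claim that, up to time $\tau^*$, $\log E_j$ changes by at most $\mu L_j$ on each interval of dormancy. We distinguish three ranges of the stage index $i$.

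*Stages $i\ge j+M$.* By (8), the change during stage $i$ is at most
$$C(\lambda_j/\lambda_i)(L_i+\ell)+C\int_{\text{stage }i}\beta\,dt.$$

*Stages $i\le j-M$.* We work in real time. We have
$$\sigma'=2\langle A^{1/2}v',A^{1/2}v\rangle,\qquad\sigma''=2|A^{1/2}v'|^2-2c|Av|^2-\beta\sigma'.$$
By (b), (9) and (18), $|\sigma'|\le C\lambda_i$ and $|\sigma''|\le C\lambda_i(\lambda_i+\beta)$. So $\psi=c'/(2c^{3/2})$ satisfies
$$|\psi|\le C\eta\lambda_i,\qquad|\psi'|\le C\eta(\lambda_i^2/\rho+\lambda_i\beta).$$
The corrected energy
$$\mathcal E=c^{1/2}x_j^2+c^{-1/2}y_j^2+\psi x_jy_j/\lambda_j=(1+O(\eta))E_j$$
has derivative
$$\mathcal E'=(\psi'-\beta\psi)x_jy_j/\lambda_j-2\beta c^{-1/2}y_j^2.$$
Hence, during stage $i$, $\log\mathcal E$ changes by at most
$$C\rho^{-1}(\lambda_i/\lambda_j)(L_i+\ell)+C\int_{\text{stage }i}\beta\,dt.$$
We convert between $\mathcal E$ and $E_j$ only at the two ends of this range of stages.

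Since $L_i+\ell\le2(1+|i-j|)L_j$, these first two ranges contribute at most $CMg^{-M}\rho^{-1}L_j+o(1)$.

*Stages $|i-j|<M$.* Each transfer contributes $O_*(1)$. On $W_i$, let $S$ be formed from the modes $i$ and $i+1$. Then
$$w=f_0(S)+f_1(S)+O(E_{i-1}+E_{i+2})+o(1).$$
The third term has bounded integral by (16). Along the linear flow in (11), the nonnegative frequencies of $f_0(S)$ belong to
$$\{0,\ g^{-1},\ 1,\ g,\ g^2,\ 2,\ 2g\}.$$
None equals $g^{j-i}$, because $j\notin\{i-1,\dots,i+2\}$ and 2 is not a power of $g$. So $f_0(S)\sin\varphi_j$ has time average zero. By equidistribution on $\mathbb T^2$ and (6), the time average of $f_1(S)\sin\varphi_j$ is $O(\rho^2)$.

By (8) and (11), the wait $W_i$ contributes at most $(Cg^{j-i}\rho^2+o(1))L_i+C_*$. Summing all three ranges, the total change is at most
$$\big(CMg^{-M}\rho^{-1}+Cg^M\rho^2+o(1)\big)L_j\le\big(C\sqrt\rho\,\log(1/\rho)+o(1)\big)L_j\le\mu L_j.$$
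This proves the claim.

At the start of each interval of dormancy we have $E_j\le\vartheta_j^3$, by the bound on $\zeta_{j-2}$ or by (16). Hence (b) improves to $E_j\le\vartheta_j^2$.

**Step 3: the wait.** Put $s=\sum_{j\le k-2}\sigma_j(\tau_k)\le\eta$. On $W_k\cap[0,\tau^*]$,
$$\sum_{j\le k-2}|\sigma_j'|\le C\sum_j\lambda_j\vartheta_j\le C\eta^6.$$
The real duration of $W_k$ is $L_k/(\eta\lambda_k)$. With $S$ formed from the modes $k$ and $k+1$, it follows that
$$|\sigma-S-s|\le C(E_{k-1}+E_{k+2})+C\vartheta_k+C\eta^5L_k(2/3)^k.\tag{19}$$
Apply Lemma 6 to these two modes, with $R=C(|\sigma-S-s|+\tilde\beta)$. Its hypotheses follow from (c), (16) and (18). Take $\hat\tau$ to be the smaller of $\tau^*$ and the midpoint of $W_k$.

For $\tau'$ between $\hat\tau$ and $\tau$, we have $|\tau-\tau'|\le\operatorname{dist}(\tau',\partial W_k)$. By (16), the first term in (19) therefore contributes at most $Ca$ to the integral in Lemma 6.

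The exponential weight is at most $\exp(C_*\sqrt\eta\,(n+k))\le2(1.1)^k$. So the other terms in (19) contribute $o(1)$.

For the damping term there are two cases.

- If $k\le n^2$, the weight is at most 2, and the contribution is $O(\gamma_0)$.
- If $k>n^2$, we use $\beta\le1/\eta$. The contribution is at most $C(1.1)^k\eta^{-2}L_k(2/3)^k=o(1)$.

We conclude that
$$|E_k(\tau)-E_k(\tau_k)|\le Ca\qquad\text{on }W_k\cap[0,\tau^*].\tag{20}$$
Since $|Y_k|\le1/100$, this strictly improves (c).

**Step 4: the transfer.** Suppose $\tau^*\ge\bar\tau_k$. If $\zeta_k=-3\mu L_{k+2}$, then Step 2 and (15) give
$$\log E_{k+2}(\bar\tau_k)\ge-4\mu L_{k+2}+0.3L_k-C_*>0,$$
contradicting (14). Hence $E_{k+2}(\bar\tau_k)=a$.

On $X_k$, compare $(E_k,E_{k+1},E_{k+2})$ with the solution of
$$(\dot U_0,\dot U_1,\dot U_2)=U_0U_1U_2\,(-1,\,-g,\,g^2)$$
that has the same initial value. This system conserves
$$U_0+U_1+U_2=1+o(1),\qquad U_1-gU_0=1-g^2E_k(\bar\tau_k)-a+o(1)>\tfrac15.$$
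It follows that $U_1>1/5$, $U_2\ge a$, and all $U_i<0.9$. Thus $U_0(\tau_{k+1})\le e^{-a\ell/5}=a/2$.

The right-hand sides of (12) are globally Lipschitz in the variables $\log E_j$. Lemma 7 and Gronwall's inequality give
$$|\log E_{k+i}-\log U_i|\le C_\ell\gamma\qquad\text{on }X_k,\quad i=0,1,2.$$
For $\gamma$ small, the three energies stay below 1 and $E_k(\tau_{k+1})\le a$. Using the second conserved quantity and (20), we also get
$$E_{k+1}(\tau_{k+1})=1-g^2E_k(\tau_k)+O(a).$$
Since $1-g^2q=q$, this proves (17).

**Step 5: closing the argument.** On $[\tau_k,\tau^*]$, Steps 1–4 and (16) show that $\hat E_j=E_j$ for every mode retained in $\xi$ during stage $k$. The omitted modes have total energy $O(e^{-3\mu d})+o(1)$. By (18),
$$|h(\sigma)-2\xi^2+2|\le\tfrac38\gamma+C\rho+Ce^{-3\mu d}+o(1)<\gamma.$$
If $\tau^*<\tau_{k+1}$ is a switching time, the same estimate holds at $\tau^*$ for the definition of $\xi$ that starts there.

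So if $\tau^*<\tau_{k+1}$, properties (a)–(c) persist beyond $\tau^*$ by continuity, contradicting maximality. Therefore $\tau^*=\tau_{k+1}$. ∎

### 5.5 Conclusion

We claim that $|Y_k|\le1/200$ for all $k\le N$. Otherwise, take the first index $k$ for which this fails. The terms of $Z$ before the $k$-th vanish. The $k$-th term is nonzero and has the sign of $Y_k$.

If $k=N$ or $|Y_k|\ge1/100$, there are no other nonzero terms. In the remaining case, (17) shows that $Y_{k+1}$ has the sign of $Y_k$ and that $|Y_{k+1}|>1/100$. The next term then has the same sign, and all later terms vanish. In both cases $Z\ne0$, contradicting (14).

Lemma 8 therefore applies with $k=N-1$. We obtain a solution $v^N$ of (3) up to the real time $t^N_N$, where $t^N_k$ denotes the real time corresponding to $\tau_k$. Its data satisfy the bounds in Proposition 4, because $E_0(0)+E_1(0)=1$ and $E_j(0)\le\vartheta_j$ for $j\ge2$.

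Now let $N\to\infty$. Along a diagonal subsequence, all the $\kappa_j$ and all the initial values $(x_j(0),y_j(0))$ converge. Hence the $\lambda_j$ and $z_j$ converge, and the data converge in $\|\cdot\|_r$. Also $t_k^N\to t_k$, where $t_k$ increases strictly to some $t_*<T$.

On $[0,t_k^N]$ we have $E_j\le2$ for all $j$, and $E_j\le\vartheta_j$ for $j\ge k+2$. So the coefficients $c^N$ are uniformly Lipschitz on compact subsets of $[0,t_*)$. A further subsequence converges locally uniformly.

Each band solves a linear equation with a bounded operator, so each band converges. The uniform bounds on the tails then give
$$(v^N,(v^N)')\to(v,v')\quad\text{in }\|\cdot\|_1,\quad\text{locally uniformly on }[0,t_*).$$
Thus $v$ solves (3) on $[0,t_*)$. Finally, $E_k(\tau_k)\ge q-1/200$ and (9) give
$$|Av(t_k)|^2+|A^{1/2}v'(t_k)|^2\ge\lambda_k^2/5\longrightarrow\infty.$$
This proves Proposition 4, and hence Theorem 1. ∎
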